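\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\wt}{\tilde{w}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\MWM}{{\sc mwm}}
\newcommand{\MCM}{{\sc mcm}}

\begin{document}

\title{Approximating Maximum Weight Matching\\ in $\Ot(m+\epsilon^{-1}\sqrt{mn})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $(1-\epsilon)$-approximate maximum weight matching of a general graph with $m$ edges and $n$ vertices can be found in $O(m\epsilon^{-1}\log\epsilon^{-1})$ time. Almost-linear time exact algorithms are now known when the graph is bipartite or unweighted, but they do not cover weighted general graphs. For these we give a randomized $(1-\epsilon)$-approximation algorithm that runs in $\Ot(m+\epsilon^{-1}\sqrt{mn})$ time and accepts arbitrary weights. Up to logarithmic factors, it is faster by a factor of $\min\{\sqrt{m/n},\epsilon^{-1}\}$ at every density and every accuracy. In particular, it runs in near-linear time whenever $\epsilon\ge\sqrt{n/m}$.
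\end{abstract}

\section{Introduction}

Primal-dual algorithms for weighted matching alternate between searching for augmenting paths and adjusting dual variables. A relative error of $\epsilon$ calls for about $\epsilon^{-1}$ such rounds, and each round may read the whole graph. We show that most of this reading can be avoided once the graph has substantially more edges than vertices.

Throughout, $G=(V,E,w)$ is a simple graph with $n$ vertices, $m$ edges, positive weights, and no isolated vertices. We abbreviate maximum weight matching and maximum cardinality matching to \MWM{} and \MCM. The weight of an \MWM{} is $\OPT$, and a $(1-\epsilon)$-\MWM{} is a matching of weight at least $(1-\epsilon)\OPT$. When the weights are integers, $N$ is the largest one. The notation $\Ot(\cdot)$ hides powers of $\log(n/\epsilon)$. Table~\ref{tbl} lists the bounds closest to ours.

\begin{table}[h]
\centering
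\caption{\label{tbl}{\sc Exact and Approximate Matching}}
\medskip
\begin{tabular}{|l|l|l|l|}\hline
Authors & Problem & Graphs & Time bound\\\hline
Micali \& Vazirani \cite{MV80} & \MCM & general & $O(m\sqrt n)$\\
Li, Li \& Zhang \cite{LLZ26} & \MCM & general & $n^{2+o(1)}$\\
OpenAI \cite{OAI26} & \MCM & general & $m^{1+o(1)}$\\\hline
van den Brand et al.\ \cite{BLN20} & \MWM, $N=n^{O(1)}$ & bipartite & $\Ot(m+n^{3/2})$\\
Chen et al.\ \cite{CKL22} & \MWM, $N=n^{O(1)}$ & bipartite & $m^{1+o(1)}$\\
Zheng \& Henzinger \cite{ZH} & $(1-\epsilon)$-\MWM & bipartite & $O(m\epsilon^{-1})$\\\hline
Duan, Pettie \& Su \cite{DPS18} & \MWM & general & $O(m\sqrt n\log(nN))$\\
Duan, Pettie \& Su \cite{DPS11} & $(1-\epsilon)$-\MWM & general & $O(m\epsilon^{-1}\log\epsilon^{-1})$\\\hline
{\bf new} & $(1-\epsilon)$-\MWM & general & $\Ot(m+\epsilon^{-1}\sqrt{mn})$\\\hline
\end{tabular}
\end{table}

\subsection{Exact Algorithms}

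Edmonds \cite{Edm65} gave the first polynomial time \MWM{} algorithm for general graphs. The scaling algorithms of Gabow and Tarjan \cite{GT91} and of Duan, Pettie, and Su \cite{DPS18} take $\Ot(m\sqrt n\log N)$ time. On bipartite graphs the problem is a minimum cost flow problem, and interior point methods are faster \cite{BLN20,CKL22}. Two recent preprints \cite{LLZ26,OAI26} treat the cardinality problem on general graphs, the second in almost-linear time. Huang and Kavitha \cite{HK12} reduce \MWM{} to $N$ cardinality computations, so this progress carries over to weighted graphs at the price of a factor $N$.

\subsection{Approximation Algorithms}

Duan, Pettie, and Su \cite{DPS11} found the first $(1-\epsilon)$-\MWM{} algorithm that runs in linear time for each fixed $\epsilon$; see \cite{DP14} for the journal version. Its running time is $O(m\epsilon^{-1}\log\epsilon^{-1})$. Zheng and Henzinger \cite{ZH} removed the logarithm on bipartite graphs. For weighted general graphs we know of no published bound that is polynomially below $m\cdot\min\{\epsilon^{-1},\sqrt n\}$, apart from algebraic algorithms for dense graphs with small weights.

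\subsection{New Results}

We compute a $(1-\epsilon)$-\MWM{} of a general graph in
\[
\Ot\bigl(m+\epsilon^{-1}\sqrt{mn}\bigr)
\]
time with high probability (Theorem~\ref{thm:main}). This is at most $\Ot(m+n\epsilon^{-2})$, so the dependence on $\epsilon$ disappears once the average degree reaches $\epsilon^{-2}$. At $\epsilon=n^{-1/2}$, where the bound of \cite{DPS11} meets that of the exact algorithms, we replace $m\sqrt n$ by $n\sqrt m$. The algorithm is combinatorial and does not use the results of \cite{CKL22} or \cite{OAI26}.

One would most like a bound of $m^{1+o(1)}\log\epsilon^{-1}$, which would also settle the exact problem. We do not prove this. Our bound gains nothing when $m=O(n)$, and its logarithmic factors make it worse than that of \cite{DPS11} for constant $\epsilon$.

\subsection{Remarks on the Method and Its Sources}

We improve a dual solution by averaging $R\approx\sqrt{m/n}$ runs of a primal-dual algorithm. Each run works with randomly lowered weights, which leave only $\Ot(n)$ edges tight at any moment. A single run may violate a true constraint by roughly $R$ times the permitted error, but the average of the runs does not. Because of this tolerance, a run needs to look for new tight edges only about once every $R$ rounds. It does so by sampling the edges whose slack has changed. Most such edges have gained slack, and including the current dual in the average raises their tolerance in later runs. This pays for the sampling.

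The primal-dual iteration is a variant of the one in \cite{DPS11}. Dismantling inherited odd sets goes back to the scaling algorithms of Gabow and Tarjan \cite{GT91}, and liquidating them to \cite{DPS18}. Solving a sequence of sparse instances and taking a union bound over their duals follows Clarkson \cite{Cla95} and, for matching, Assadi \cite{Ass24}. Our exponential offsets are those of Kalai and Vempala \cite{KV05}. Expander decompositions were used to detect changing slacks in bipartite graphs in \cite{BLN20}. The closest earlier work is that of Li, Li, and Zhang \cite{LLZ26} on the cardinality problem. They sample the edges affected by a dual step, pay with a logarithmic potential, and leave large odd sets out of the step. What we add is the averaging of runs with their intermediate duals, a fast uncrossing procedure that supports it, and a rule that chooses the odd sets to give up by their volume in each expander.

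\subsection{Organization}

Section~\ref{sec:prelim} sets up the notation and shows how to add dual solutions. Section~\ref{sec:run} describes one run, assuming that its tight edges are supplied. Section~\ref{sec:stage} combines the runs, shows how to supply those edges, and proves the theorem.

\section{Preliminaries}\label{sec:prelim}

As in \cite{DPS11}, we round each weight down to a multiple of $\epsilon\max_e w(e)/n$ and discard edges of weight zero. This loses at most $\epsilon\OPT/2$, so after rescaling $\epsilon$ it suffices to solve the rounded instance. If $\epsilon<1/n$, the exact algorithm of \cite{GT91} already meets our bound. We therefore assume that $\epsilon\ge 1/n$ and that $n$ is large.

Fix powers of two $\Lambda=\Theta(\log n)$, with a large enough constant, and $D=\Theta(\epsilon^{-1}\log^c n)$. Scale the weights to be integers between $nD^2$ and $n^{O(1)}$. A quantity is {\em negligible} if it is at most $\OPT\cdot(\log n)^{O(1)}/D$, with an exponent that does not depend on $c$. For example, $nD$ is negligible. We choose the constant $c$ last, so that each negligible quantity below is at most $\epsilon\OPT/1000$.

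The {\em class} $W(e)$ of an edge is the largest power of two not exceeding $w(e)$, and its {\em unit} is $\mu(e)=\Lambda W(e)/D$. There are $O(\log n)$ classes. Within one class we write $W$ and $\mu$. Let $M_0$ be the greedy matching, so that $\OPT/2\le w(M_0)\le\OPT$. We write $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$.

\subsection{Blossoms and Dual Solutions}

We use the standard theory of blossoms; see \cite[\S2.1]{DPS11}. A blossom $B$ is formed from an odd cycle of smaller blossoms or vertices, its {\em children}. It contains $(|B|-1)/2$ matched edges, which miss only its {\em base}. The base can be moved to any vertex of $B$ by rematching along the cycles.

\begin{definition}
A {\em dual} $A=(y,z)$ consists of values $y(v)\ge0$ on the vertices and values $z(B)\ge0$ on a laminar family of odd sets of size at least three. Its {\em load} on an edge and its {\em objective} are
\[
A(uv)=y(u)+y(v)+2\sum_{B\ni u,v}z(B),\qquad |A|=\sum_v y(v)+\sum_B(|B|-1)z(B).
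\]
The {\em slack} of $e$ is $s_A(e)=A(e)-w(e)$. It may be negative.
\end{definition}

Our $z$ is half the customary one. For every matching $M$,
\begin{equation}\label{eq:cs}
|A|=\sum_{e\in M}A(e)+\sum_{v\text{ free}}y(v)+\sum_B z(B)\bigl(|B|-1-2|M\cap E(B)|\bigr),
\end{equation}
and all terms of the last two sums are nonnegative. In particular, $|A|\ge\OPT$ if no slack is negative.

A second description is often more convenient. Add a point $\infty$ that lies in no set, let $\cut(u,v)$ be the total $z$-value of the sets containing exactly one of $u$ and $v$, and put $Y(v)=y(v)+\cut(v,\infty)$. Then
\begin{equation}\label{eq:cut}
A(uv)=Y(u)+Y(v)-\cut(u,v),\qquad |A|=\sum_vY(v)-\sum_Bz(B).
\end{equation}
To {\em liquidate} an amount $x\le z(B)$ of $B$ is to subtract $x$ from $z(B)$ and add $x$ to $y(v)$ for all $v\in B$. This adds $x$ to the objective and to the load of each edge leaving $B$, and changes no other load. After $\Ot(n)$ preprocessing of a dual, any load can be evaluated by one lowest common ancestor query.

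\subsection{Adding Duals}

Define a grid by $t_0=0$ and $t_{i+1}=t_i+\delta_i$, where $\delta_i$ is the largest power of two not exceeding $\max\{1,t_i/D\}$. It has $\Ot(D)$ points below $n^{O(1)}$. The {\em depth} of a set $B$ is $h(B)=\sum_{B'\supseteq B}z(B')$. A dual is {\em regular} if $y$ is integral and all depths are grid points. Its {\em layer} $i$ consists of the maximal sets of depth greater than $t_i$, and has {\em thickness} $\delta_i$. The sets of a layer are disjoint, and $z(B)$ is the total thickness of the layers to which $B$ belongs.

\begin{lemma}\label{lem:round}
A dual $A$ can be made regular in $\Ot(n)$ time so that no load decreases and the objective grows by at most $|A|/D+2n$.
\end{lemma}

\begin{proof}
Round each $y(v)$ up to an integer and each depth up to the grid. Let $k(B)$ be the number of children of $B$ in the laminar forest whose leaves are the vertices. Then $\sum_B(|B|-1)z(B)=\sum_B(k(B)-1)h(B)$ and $\sum_B(k(B)-1)\le n$. Each depth grows by at most $1+h(B)/D$.
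\end{proof}

\begin{lemma}\label{lem:add}
Given duals $A_1,\ldots,A_q$ with objectives $n^{O(1)}$, we can find in $\Ot(qnD)$ time an integral dual $A$ with $A(e)\ge\sum_iA_i(e)$ for all $e$ and $|A|\le\sum_i\bigl((1+1/D)|A_i|+2n\bigr)$.
\end{lemma}

\begin{proof}
Make each $A_i$ regular, let $Y$ be the sum of their vectors $Y$, and take all their layers together as one weighted family. We turn it into a laminar family of odd sets, singletons allowed, without changing its total weight or increasing $\cut$ on any pair from $V\cup\{\infty\}$. We then put $y(v)=Y(v)-\cut(v,\infty)\ge0$ and discard the singletons. By (\ref{eq:cut}) this gives the lemma.

Insert the layers one at a time, thickest first, into a laminar family that is initially empty. When a layer of thickness $\delta$ is inserted, all weights are multiples of $\delta$, so we regard the family as a multiset of sets of weight $\delta$. Call the sets of the new layer {\em colors} and the remaining vertices {\em blank}. Process the members $B$ of the multiset from the leaves upward, as follows.
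\begin{enumerate}
\item For each color $S$ with $|S\cap B|$ even, replace $S$ and $B$ by $S\setminus B$ and $B\setminus S$.
\item For each color $S$ with $|S\cap B|$ odd, output $S\cap B$, delete the color $S$, and replace $B$ by $B\cup S$.
\item Make the resulting set $B$ a color.
\end{enumerate}
At the end, output the colors. The colors stay disjoint. Each replacement exchanges two odd sets for two odd sets, and no pair of points is separated more often afterward.

Say that two vertices are {\em alike} if they have the same color or are both blank. If they are alike and lie on the same side of $B$, they are still alike after $B$ is processed. A set output in step 2 consists of alike vertices and lies inside the member that produced it. Every later member contains that one or is disjoint from it, so the vertices of the output set stay alike. Hence every later output contains this set or is disjoint from it. The output family is therefore laminar, and it has $O(n)$ distinct sets.

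After one copy of $B$ is processed, its vertices form at most two groups, one blank and one colored. After a second copy, $B$ lies inside one color, so each further copy merely outputs $B$. Thus a set passes at most two groups to its parent, each with a list of its maximal output sets and uncovered vertices. With a union-find structure on the colors, one layer takes $\Ot(n)$ time.
\end{proof}

\subsection{Two Known Subroutines}

\begin{fact}[{Gabow and Tarjan \cite[\S8]{GT91}}]\label{fact:gt}
Given a graph, a matching, and a set of free vertices called roots, one can find in near-linear time a maximal set of vertex-disjoint augmenting paths, each with a root at one or both ends.
\end{fact}

Their depth-first procedure searches from the free vertices one at a time, and we start it only from the roots.

The {\em volume} of a vertex set is the sum of its degrees. A graph is a {\em $\phi$-expander} if, for every set with at most half the total volume, the number of edges leaving the set is at least $\phi$ times its volume.

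\begin{fact}[Bernstein et al.\ \cite{BBG22}, using \cite{SW19}]\label{fact:exp}
For some $\phi=(\log n)^{-O(1)}$, the edges of a graph can be kept partitioned into $\phi$-expanders under insertions and deletions, with each vertex in $\Ot(1)$ of the expanders. The amortized time per update is $\Ot(1)$. This holds with high probability against an adaptive adversary.
\end{fact}

\section{A Scaling Algorithm that Starts from a Given Dual}\label{sec:run}

A {\em run} receives a regular dual $A_0=(y_0,z_0)$, integral {\em working weights} $\wt$, and a number $\Gamma$, such that
\begin{equation}\label{eq:input}
\wt(e)\le w(e)+\mu(e)\le A_0(e)\ \text{ for all } e,\qquad |A_0|\le4\OPT,\qquad \epsilon\OPT/8\le\Gamma\le\OPT .
\end{equation}
It either lowers the objective by about $2\Gamma$ or finds a matching whose weight is close to the final objective. Section~\ref{sec:stage} also needs the objective to stay near or below $|A_0|$ {\em throughout} the run. This is why we cannot start from uniform duals, as \cite{DPS11} does.

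\subsection{The Algorithm}

The run maintains a matching $M$ and a nested set of blossoms, both initially empty, and a dual $A$, initially $A_0$. The odd sets of $A_0$ are called {\em inherited}. They are not blossoms and are never contracted. A {\em node} is a maximal blossom or a vertex in no blossom. A vertex is {\em fresh} until it is first matched or {\em retired}. A retired vertex is a free vertex from which we no longer search.

Each iteration has a step $\delta$, a set of {\em permitted} edges, and a set of {\em target} vertices. It also has a set of {\em roots}, which are nodes containing a fresh vertex and no target.

\begin{definition}
An edge $e$ is {\em eligible} if it is permitted and unmatched, joins two different nodes, and satisfies $A(e)\le\wt(e)$.
\end{definition}

The $z$-value of a blossom can be smaller than the step, so we need a rule for raising the duals of a node. To {\em lift} a node by $\delta$, walk down from it, always to a largest child, and liquidate the blossoms on the way until a total of $\delta$ has been liquidated. If the walk reaches a vertex first, add the remainder to the $y$-value of that vertex. A vertex of the node is {\em missed} if its $y$-value rises by less than $\delta$. The run is given in Figure~\ref{fig:run}.

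\begin{figure}[ht]
\centering
\framebox{\begin{minipage}{6.1in}
\underline{An iteration with step $\delta$:}
\begin{enumerate}
\item {\bf Augmentation.} Let $H$ be the graph on the nodes formed by the matched and eligible edges. Attach a free pendant vertex to each matched node that contains a target. Find a maximal set $\Psi$ of disjoint augmenting paths from the roots, and augment along them. If a path ends at a pendant, its last node is left free, with a target as its base. Retire that target.
\item {\bf Labeling.} In $H$ minus the paths of $\Psi$, grow Edmonds' forest from the remaining roots and shrink its blossoms. Its even nodes are {\em outer}. Every other node adjacent in $H$ to an outer node is {\em inner}, even if it lies on $\Psi$.
\item {\bf Dual adjustment.} For each outer node, subtract $\delta$ from the $y$-values of its vertices and, if it is a blossom, add $\delta$ to its $z$-value. Lift each inner node by $\delta$.
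\item Dissolve maximal blossoms with $z$-value zero until none is left.
\end{enumerate}

\underline{Phase I.} For each layer $i$ of $A_0$, deepest first:
\begin{itemize}
\item[] Do one iteration with $\delta=\delta_i$. An edge is permitted if it lies inside a set of the layer. There are no targets, and the roots are the free nodes inside the sets of the layer. End the iteration by liquidating $\delta_i$ of each set of the layer.
\end{itemize}

\underline{Phase II.} For each {\em scale} $\delta=1,2,4,\ldots$:
\begin{itemize}
\item[] Do $\Lambda D$ iterations with step $\delta$. In each, the targets are the vertices with $y(v)<D\delta$, and an edge is permitted unless both ends are targets. Before the augmentation, if a node contains a fresh vertex and a target, move its base to a target and retire that target. The remaining nodes with a fresh vertex are the roots.
\item[] Let $k$ be the number of fresh vertices at the end of the scale. Stop if $k=0$ or $k\Lambda D\delta\ge2\Gamma$.
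\end{itemize}
\end{minipage}}
\caption{\label{fig:run}One run.}
\end{figure}

\subsection{Analysis of a Run}

Since $\Psi$ is maximal, no outer node contains a target, no edge of $H$ joins two outer nodes, and every inner node off $\Psi$ is matched to an outer node. In Phase I no $y$-value is lower after an iteration than before it, because of the closing liquidation. The matched edges and blossoms lie inside the sets of the current layer, and the inherited sets strictly inside those are exhausted. In Phase II no inherited set is left, and a $y$-value falls only if it is at least $D\delta$. Thus $A$ is an integral dual between iterations. There are $O(\log n)$ scales and $\Ot(D)$ iterations, and an iteration lowers no load by more than $2\delta$.

Call an iteration {\em active} for class $W$ if $\delta\le6W/D$. The active iterations of a class are consecutive, and their steps sum to $O(\Lambda W)$. A permitted edge has load at least $2t_{i+1}$ in Phase I and at least $D\delta$ in Phase II, whereas $\wt(e)\le3W(e)$. Hence an edge can be eligible only in the active iterations of its class.

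Lemmas~\ref{lem:dom} and \ref{lem:tight} are our relaxations of complementary slackness.

\begin{lemma}[Near domination]\label{lem:dom}
Between iterations, $A(e)\ge\wt(e)-\mu(e)$ for every edge $e$.
\end{lemma}

\begin{proof}
No vertex is missed in Phase I, since all $z$-values of blossoms are then multiples of the step. Within a scale of Phase II, a vertex $v$ can be missed only if its node is a blossom formed before the scale, and afterward its node is at most half as large. So $v$ is missed at most $\log_2n$ times per scale.

Suppose that an iteration lowers $A(e)$ and leaves it below $\wt(e)$. Then $e$ is permitted and has an outer end. Its new load is at least $2t_i$ in Phase I and at least $D\delta/2$ in Phase II, so the iteration is active for $e$. If $A(e)\le\wt(e)$ held beforehand, then $e$ is an edge of $H$ and its other end is inner. In that case the other end was missed, and the load fell by at most $\delta$. With $\delta^*=6W(e)/D$ it follows that
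\[
\wt(e)-A(e)\le 2\delta^*+2\log_2n\,(\delta^*+\delta^*/2+\cdots)\le\mu(e).\qedhere
\]
\end{proof}

\begin{lemma}[Near tightness]\label{lem:tight}
Let $Z$ be the largest objective so far. Between iterations,
\[
\sum_{e\in M}\bigl(A(e)-\wt(e)\bigr)\le O\bigl((\OPT+Z\log^2n)/D\bigr).
\]
\end{lemma}

\begin{proof}
Call an edge {\em structural} while it is matched or lies on the cycle of a blossom. An edge is eligible when it becomes structural, so $A(e)\le\wt(e)$ at that time. There are two ways for its load to grow while it stays structural.

First, $e$ may be a matched edge between two nodes, one inner and the other not outer. Then $e$ lies on $\Psi$ and became structural in this iteration. Its load grows by at most $2\delta\le12w(e)/D$. These increases contribute $O(\OPT/D)$ to the sum.

Second, $e$ may lie inside a lifted node and leave one of the liquidated blossoms, or the vertex at which the lift ends. All blossoms containing $e$ are then dissolved, so $e$ stays structural only if it is matched. If the base of the node is not missed, there is no such matched edge. Otherwise the loads of these edges grow by at most $\delta$ in total, because at most one matched edge leaves any blossom or vertex. It remains to count the missed bases in one scale.

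Let $K$ be the set of vertices that have been non-targets at some point in the scale. They keep $y$-values of at least $D\delta/2$ for the rest of the scale, so $|K|\le2Z/(D\delta)$. Each augmenting path uses up a fresh vertex of $K$, so the scale has at most $|K|$ paths. Whenever a base is missed, call its node at the end of the iteration a {\em piece}. The pieces are vertices or blossoms formed before the scale. They form a laminar family, and nested pieces differ in size by a factor of at least two. Hence their number is at most $1+\log_2n$ times the number of minimal pieces, and the minimal pieces are disjoint.

Consider a minimal piece with no vertex in $K$. When it is created, its base is matched by a permitted edge, hence to a vertex of $K$, or has just been retired at the end of a path. No part of the piece is ever outer, and any of its nodes that is rematched by an augmentation gets a mate in $K$. So the piece still contains a vertex matched to $K$, unless a path has ended in it. There are therefore at most $3|K|$ minimal pieces. The scale contributes $O(\delta|K|\log n)=O(Z\log n/D)$.
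\end{proof}

\begin{lemma}\label{lem:run}
Every dual $A$ of the run satisfies $|A|\le|A_0|+\Gamma/10$. The final dual $A^*$ and the final matching $M$ satisfy
\[
|A^*|\le\max\{|A_0|-2\Gamma,\ w(M)\}+\Gamma/10 .
\]
\end{lemma}

\begin{proof}
A vertex retired at scale $\delta$ can be lifted only in the iteration that retires it, so its $y$-value is at most $2D\delta$ for as long as it stays free. Each retirement uses up a fresh vertex. Those at scale $1$ account for at most $2nD$ in total, which is negligible. If scale $2\delta$ is reached, it begins with fewer than $2\Gamma/(\Lambda D\delta)$ fresh vertices, so its retirements account for at most $8\Gamma/\Lambda$. By the choice of $\Lambda$, the $y$-values of the free retired vertices always sum to at most $\Gamma/20$.

Apply (\ref{eq:cs}) to $A$ and to $A_0$ with the current $M$, and subtract. Blossoms contribute nothing to the last sum of (\ref{eq:cs}), the $z$-values of inherited sets have not grown, and $A_0(e)\ge\wt(e)$. Thus
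\[
|A|\le|A_0|+\sum_{e\in M}\bigl(A(e)-\wt(e)\bigr)+\Gamma/20-\sum_{v\text{ fresh}}\bigl(y_0(v)-y(v)\bigr).
\]
The last sum is nonnegative. With Lemma~\ref{lem:tight} this gives $Z=O(\OPT)$, so the bound of that lemma is negligible. The first claim follows.

Each vertex that is fresh at the end of scale $\delta$ has lost $\Lambda D\delta$ during the scale. So if the run stops with $k>0$, the last sum is at least $2\Gamma$. If it stops with $k=0$, then (\ref{eq:cs}) gives $|A^*|\le\sum_{e\in M}A^*(e)+\Gamma/20$, and this sum exceeds $w(M)$ by at most a negligible amount.
\end{proof}

\section{The $\Ot(m+\epsilon^{-1}\sqrt{mn})$-Time Algorithm}\label{sec:stage}

\subsection{Averaging the Runs}

The algorithm proceeds in {\em stages}. A stage receives $A_0$ and $\Gamma$ as in (\ref{eq:input}) and performs up to $R$ runs, all starting from $A_0$. Here $R$ is the least power of two with $R\ge\max\{1,\sqrt{m/n}\}$.

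For each class put $\tau_0=64R\mu$, and let $\kappa=\lceil\log_2m\rceil$. At the start of the stage each edge draws two independent offsets:
\begin{itemize}
\item $U(e)$ is uniform on $\{0,\mu,2\mu,\ldots,(R^2-1)\mu\}$;
\item $L(e)\in\{0,\tau_0,\ldots,\kappa\tau_0\}$ has $\Pr[L(e)\le i\tau_0]=2^{i-\kappa}$ for $0\le i\le\kappa$.
\end{itemize}
Each run adds a convex combination of duals to a sum $\Sigma$. We turn the combination into a single dual by Lemma~\ref{lem:add}. We store $\Sigma$ as $O(\log R)$ duals, merged by the same lemma in the manner of a binary counter. After $r$ runs, the {\em balance} of $e$ is
\[
T(e)=L(e)+\Sigma(e)-r\,w(e).
\]
It can be evaluated in $\Ot(1)$ time. Figure~\ref{fig:stage} gives the stage. The buckets, the queries, and the rest of the list $\mathcal A$ are defined in Sections~\ref{sec:query} and~\ref{sec:find}.

\begin{figure}[ht]
\centering
\framebox{\begin{minipage}{6.1in}
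Draw $U$ and $L$, set $\Sigma\leftarrow0$, and file every edge. Repeat $R$ times:
\begin{enumerate}
\item Do a run from $A_0$ with $\wt(e)=w(e)+\mu(e)-\min\{U(e),T(e)\}$. If its matching has $w(M)\ge|A_0|-2\Gamma$, return $M$.
\item Let $\mathcal A$ be a list of $J=O(\log^2n)$ duals of the run, including $A_0$ and $A^*$. Query every bucket with every $A\in\mathcal A$. Obtain $\hat A$ from $A$ by liquidating each set by the largest amount that any of these queries requests for it.
\item Add $\frac12\hat A^*+\frac1{2J}\sum_{A\in\mathcal A}\hat A$ to $\Sigma$.
\item Refile the critical edges and the edges sampled in step 2.
\end{enumerate}
Return a regular dual whose loads are at least those of $(1+\eta)\Sigma/R$, where $\eta=\Theta(\Lambda^2/D)$, computed by Lemmas~\ref{lem:add} and \ref{lem:round}.
\end{minipage}}
\caption{\label{fig:stage}One stage.}
\end{figure}

By Lemma~\ref{lem:dom}, every dual $A$ of a run satisfies
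\begin{equation}\label{eq:feas}
s_A(e)+U(e)\ge0\quad\text{and}\quad s_A(e)+T(e)\ge0\qquad\text{for all }e.
\end{equation}
Liquidation and merging only raise loads. So the balances stay nonnegative by induction, and the working weights satisfy (\ref{eq:input}).

\begin{lemma}\label{lem:stage}
Suppose that the total amount liquidated in step 2, divided by $R$, is negligible. Then the stage returns either a matching with $w(M)\ge|A_0|-2\Gamma$, or a regular dual $A_1$ with $A_1(e)\ge w(e)+\mu(e)$ for all $e$ and $|A_1|\le|A_0|-\Gamma/2$.
\end{lemma}

\begin{proof}
Suppose that no matching is returned. By Lemma~\ref{lem:run}, each combination in step 3 has objective at most $|A_0|-0.9\Gamma$, apart from the liquidations. The merging, the final rounding, and the factor $1+\eta$ add a negligible amount to the average. Since $T(e)\ge0$ at the end,
\[
\Sigma(e)/R\ge w(e)-64\kappa\mu(e)\ge\bigl(1-O(\Lambda^2/D)\bigr)w(e).
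\]
A suitable $\eta$ therefore gives $A_1(e)\ge w(e)+\mu(e)$.
\end{proof}

The offsets keep few edges close to tight, however the duals depend on them.

\begin{lemma}\label{lem:noise}
With high probability, the following hold for the edges of each class and every dual $A$ of every run.
\begin{enumerate}
\item For each $a\ge\mu$, at most $\Ot(na/\mu)$ edges have $s_A(e)+U(e)\le a$. At most $\Ot(nD)$ have $U(e)\le3W$.
\item $\sum_e s_A(e)^-=\Ot(m\mu)$.
\item At most $\Ot(n)$ edges have $s_A(e)+T(e)<\tau_0$, and at most $\Ot(n)$ have $T(e)<\tau_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider all vectors $g$ obtained by adding the loads of at most $\Lambda$ integral duals with objective $n^{O(1)}$ and subtracting $rw$ for some $0\le r\le R+1$. This family does not depend on the offsets, and it has size $\exp(\Ot(n))$. It contains $0$, $s_A$, $T-L$, and $s_A+T-L$. We bound each failure probability for a fixed $g$ and take a union bound.

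For Part 1, the number of edges with $0\le g(e)+U(e)\le a$ is a sum of independent indicators with mean $O(ma/(\mu R^2))=O(na/\mu)$. Apply the Chernoff bound and (\ref{eq:feas}).

For Part 2, the probability that $g(e)+U(e)\ge0$ for all $e$ is at most $\exp\bigl(-\sum_eg(e)^-/(\mu R^2)\bigr)$. So every $g$ with this property has $\sum_eg(e)^-=\Ot(n\mu R^2)=\Ot(m\mu)$.

For Part 3, let $X_e$ be $0$, $2$, or $1$ according as $g(e)+L(e)$ is negative, lies in $[0,\tau_0)$, or is at least $\tau_0$. For every integer $i$ we have $\Pr[L(e)=i\tau_0]\le\Pr[L(e)<i\tau_0]+1/m$. Hence $\mathbb E X_e\le1+1/m$ and $\mathbb E\prod_eX_e<3$. By Markov's inequality, the probability that $g+L$ is nonnegative and has at least $k$ entries below $\tau_0$ is less than $3\cdot2^{-k}$.
\end{proof}

\subsection{Sampling the Edges Whose Load Has Changed}\label{sec:query}

To {\em file} an edge is to evaluate its balance and place it accordingly. If $T(e)<\tau_0$, the edge is {\em critical}. Otherwise it goes into the {\em bucket} $(W,\tau)$, where $W$ is its class and $\tau$ is the power of two with $\tau\le T(e)<2\tau$. There are $O(\log^2n)$ buckets, and they do not change during a run. We orient each edge arbitrarily and view a bucket as a bipartite graph between a left and a right copy of $V$. We keep it partitioned into expanders by Fact~\ref{fact:exp}.

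For a bucket $(W,\tau)$ put $b=\min\{\tau,2W\}$, and let $\theta\ge1$ be a threshold to be chosen later. Fix a vertex cover of the class, consisting of the ends of a maximal matching. Its size is $\nu\le2\OPT/W$.

In an expander, changes of the form $p(u)-p(v)$ are easy to locate. Odd sets spoil this form. We treat those of small volume by enumeration and liquidate part of the others, which creates enough slack to pay for them.

\begin{lemma}\label{lem:query}
There is a {\em query} that takes a bucket and a dual $A$, requests liquidations in $A$ and in $A_0$, computes a number $Q$, and samples edges of the bucket. It defines numbers $\ell(e)\ge0$, each at most the combined increase of $A(e)$ and $A_0(e)$ under the requests. With the {\em charge} of $e$ defined as
\[
c_A(e)=\min\bigl\{|A(e)-A_0(e)|+\ell(e),\ b\bigr\}/\tau ,
\]
the following hold.
\begin{enumerate}
\item Each edge is sampled with probability at least $\min\{1,\Lambda c_A(e)\}$.
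\item The requests total at most $4\tau\sum_ec_A(e)/(\phi\theta)$.
\item $Q=\Ot\bigl(\tau\sum_ec_A(e)+b\sqrt{\theta\nu n}\bigr)$.
\item With high probability the query takes $\Ot\bigl(n+(Q+b\sqrt{\theta\nu n})/\tau\bigr)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat each expander $X$ separately, and degrees and volumes refer to $X$. Each odd set of $A$ splits $V(X)$ in two. Call the part of smaller volume its {\em side}, and break ties in favor of the part avoiding a fixed vertex. Two sides cannot cover $V(X)$, so the sides form a laminar family. The weight of a side is the total $z$-value of the sets that have this side. By (\ref{eq:cut}),
\[
A(uv)=\pi(u)+\pi(v)+2\cdot(\text{weight of the sides containing both $u$ and $v$}),
\]
where $\pi(v)$ is $Y(v)$ minus the weight of the sides containing $v$. A side is {\em large} if its volume is at least $\theta$, and {\em small} otherwise. Let $\beta(v)$ be the weight of the large sides containing $v$. Define sides, $\pi_0$, and $\beta_0$ from $A_0$ in the same way, and put
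\[
\gamma(v)=\min\{\beta(v),b\}+\min\{\beta_0(v),b\}.
\]
An edge is {\em local} if both ends lie in one small side of $A$ or of $A_0$.

\paragraph{Requests.}
For each of the two duals, go down the forest of large sides and request the first $b$ units of weight along every downward path. The amount for a side is divided among the odd sets that have this side. The requests on sides containing $v$ then total exactly $\gamma(v)$. Let $\ell(e)$ be the total request on sides that $e$ leaves. Then $\ell(uv)\le\gamma(u)+\gamma(v)\le4b$, so $\ell(e)\le4\tau c_A(e)$. By expansion,
\begin{equation}\label{eq:gamma}
\phi\sum_v\deg(v)\gamma(v)\le\sum_e\ell(e)\le4\tau\sum_ec_A(e).
\end{equation}
Large sides have volume at least $\theta$, so the requests total at most $\sum_v\deg(v)\gamma(v)/\theta$. This proves Part 2.

\paragraph{Local edges.}
Let $S$ be a maximal small side containing $a$ copies of cover vertices. The edges inside $S$ are among its fewer than $\theta$ incident edges. They are also among the at most $a|S|$ pairs in $S$ that include a cover vertex. Take the shorter list as the {\em candidates} of $S$; it has length at most $\sqrt{\theta a|S|}$. The maximal small sides of one dual in one expander are disjoint, and each vertex lies in $\Ot(1)$ expanders. By the Cauchy--Schwarz inequality, the bucket has $\Ot(\sqrt{\theta\nu n})$ candidates, and hence at most that many local edges. Sample each candidate with probability $\min\{1,\Lambda b/\tau\}$, and look up sampled pairs in a dictionary. This gives Part 1 for local edges.

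\paragraph{Other edges.}
Let $p=\pi-\pi_0$ on left vertices and $p=\pi_0-\pi$ on right vertices. If $uv$ is not local, every side containing both ends is large. Therefore
\begin{equation}\label{eq:close}
\Bigl|\min\{|A(uv)-A_0(uv)|,b\}-\min\{|p(u)-p(v)|,b\}\Bigr|\le\gamma(u)+\gamma(v).
\end{equation}
Let $p^*$ be a median of $p$ with respect to volume, and let $f(v)$ be $p(v)-p^*$ clipped to $[-b,b]$. Put $q(v)=|f(v)|+\gamma(v)$, and let $Q$ be the sum of $\deg(v)q(v)$ over all expanders and vertices. By (\ref{eq:close}), a non-local edge has $\tau c_A(uv)\le2q(u)+2q(v)$. Sampling each edge at $v$ with probability $\min\{1,4\Lambda q(v)/\tau\}$ completes Part 1.

Applying expansion to the level sets of $f$ gives
\[
\phi\sum_v\deg(v)|f(v)|\le\sum_{uv}|f(u)-f(v)|\le2\sum_{uv}\min\{|p(u)-p(v)|,b\}.
\]
Bound the last summand by $b$ on local edges and by (\ref{eq:close}) on the others. With (\ref{eq:gamma}) this proves Part 3.

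\paragraph{Time.}
Using lowest common ancestors, we restrict the laminar forest of a dual to $V(X)$ in $\Ot(|V(X)|)$ time. This yields the sides and all the vertex quantities above. The odd sets with a given nonempty side occupy at most two vertical paths of the forest, so requests are recorded as operations on paths. Sampling from a list takes time proportional to the number of items drawn, up to logarithmic factors, and the candidate lists need not be written out. This proves Part 4.
\end{proof}

The next two lemmas show that the sampling keeps the buckets accurate and that the charges are small in total.

\begin{lemma}\label{lem:safe}
With high probability, at the start of every run, each edge in a bucket $(W,\tau)$ has been charged less than $1/4$ in step 2 since it was last filed, and it has $T(e)\ge\tau/2$.
\end{lemma}

\begin{proof}
Given the past, a query that charges $c$ to an edge fails to sample it with probability at most $e^{-\Lambda c}$. So the probability that the edge collects a charge of $1/4$ without being sampled is at most $e^{-\Lambda/4}$. A union bound over edges and filing times gives the first claim.

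Since $s_{A_0}(e)\ge0$ and loads are nonnegative, $s_A(e)^-\le\min\{|A(e)-A_0(e)|,2W\}$. When $c_A(e)<1/4$, this is at most $\tau c_A(e)$. Hence the balance has fallen by less than $\tau/4$ since the edge was filed.
\end{proof}

\begin{lemma}\label{lem:charge}
With high probability, the charges made in step 2 total at most $\Pi m$ over the stage, where $\Pi=(\log n)^{O(1)}$ does not depend on the thresholds $\theta$.
\end{lemma}

\begin{proof}
Fix a class. For an edge $e$ and a run, let $\sigma=\sum_{A\in\mathcal A}s_A(e)^-$, and let $T$ and $T'$ be the balances before and after the run. By Lemma~\ref{lem:noise}(2), the sum of $\sigma/\tau_0$ over all edges and runs is $\Ot(Rm\mu/\tau_0)=\Ot(m)$. The potential $\psi(e)=\ln(T(e)+\tau_0)$ has range $O(\log n)$, and it falls by at most $\sigma/\tau_0$ in a run. So the increases of all the potentials also total $\Ot(m)$.

Suppose that $e$ is in bucket $(W,\tau)$, and let $C=\sum_{A\in\mathcal A}c_A(e)\le J$ be its charge in this run. Each of $|A(e)-A_0(e)|$ and $\ell(e)$ is at most $s_{\hat A}(e)^++s_A(e)^-+s_{\hat A_0}(e)^+$. Writing $P=\sum_{A\in\mathcal A}s_{\hat A}(e)^+$, we get $\tau C\le4JP+2\sigma$. Step 3 gives $T'-T\ge P/(2J)-\sigma$, and so
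\[
T'-T\ge\frac{\tau C}{8J^2}-2\sigma .
\]
If $\sigma\ge\tau C/(32J^2)$, then $C\le32J^2\sigma/\tau_0$. Otherwise, if $T\le8\tau$, then $\psi(e)$ rises by $\Omega(C/J^2)$. In the remaining case $T>8\tau$, so $\psi(e)$ has risen by $\Omega(1)$ since $e$ was filed. By Lemma~\ref{lem:safe}, the whole charge between two filings is at most $J+1$. Each of the three cases therefore contributes $\Ot(m)$.
\end{proof}

We now choose the threshold of bucket $(W,\tau)$ to be
\[
\theta=\left\lceil\frac{4\Pi m\tau D}{\phi R\,w(M_0)}\right\rceil .
\]
By Lemmas~\ref{lem:query}(2) and \ref{lem:charge}, the requests of one bucket in step 2 total at most $R\,w(M_0)/D$ over the stage. Thus the hypothesis of Lemma~\ref{lem:stage} holds. Moreover, $\tau D/R=64\Lambda W\tau/\tau_0$ and $\nu\le4w(M_0)/W$, so $\theta\nu=\Ot(m\tau/\tau_0)$. Since $\tau\ge\tau_0$ and $W/\tau_0\le D/R$,
\begin{equation}\label{eq:overhead}
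\frac W\tau\sqrt{\theta\nu n}=\Ot\Bigl(\frac DR\sqrt{mn}\Bigr).
\end{equation}

\subsection{Finding the Eligible Edges}\label{sec:find}

An eligible edge satisfies $s_A(e)+U(e)\le\mu$ or $s_A(e)+T(e)\le\mu$. We find the edges of each kind separately for each class, at the start of each of its active iterations. The {\em clock} of the class is the sum of the steps of its active iterations so far. It runs up to $O(\Lambda W)$, and a slack falls by at most two per unit of the clock.

\paragraph{Edges with $s_A(e)+U(e)\le\mu$.}
Only the $\Ot(nD)$ edges with $U(e)\le3W$ can qualify. We list them once per stage and evaluate them all at clock zero. When an evaluation finds $s_A(e)+U(e)=\mu+a$, we evaluate the edge again at the first later iteration by which the clock has advanced at least $a/2$. It cannot qualify earlier.

By Lemma~\ref{lem:noise}(1), each iteration has $\Ot(n)$ evaluations with $a<\mu$. For a power of two $x\ge\mu$, divide the clock into intervals of length $x$. In one interval, an edge has $O(1)$ evaluations with $x\le a<2x$. Every such edge had $s_A(e)+U(e)=O(x)$ at the first iteration of the interval, so there are $\Ot(\min\{nx/\mu,nD\})$ of them. Summing over the $O(1+\Lambda W/x)$ intervals and over $x$ gives $\Ot(nD)$ evaluations per run.

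\paragraph{Edges with $s_A(e)+T(e)\le\mu$.}
A {\em $\tau$-checkpoint} is the start of the first active iteration at which the clock has reached a given multiple of $\tau/16$, zero included. Every $\tau$-checkpoint is a $\tau_0$-checkpoint. At each $\tau$-checkpoint we query the bucket $(W,\tau)$ with the current dual, provided that $\tau\le4W$, and we ignore the requests. An edge with $s_A(e)\le-\tau/8$ has charge at least $1/8$, so it is certain to be sampled. We {\em watch} exactly these edges of the bucket until the next $\tau$-checkpoint. Critical edges are always watched.

By Lemma~\ref{lem:safe}, an unwatched edge in such a bucket has
\[
s_A(e)+T(e)>-\tau/8-\tau/8+\tau/2>\mu
\]
until the next $\tau$-checkpoint. An edge in a bucket with $\tau\ge8W$ has $T(e)\ge4W$ and never qualifies. At each $\tau_0$-checkpoint we scan the watched edges and select those with $s_A(e)+T(e)<\tau_0$. No other edge can qualify before the next $\tau_0$-checkpoint. By Lemma~\ref{lem:noise}(3) only $\Ot(n)$ edges are selected, and we test them in every iteration.

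We can now complete the definition of $\mathcal A$. Besides $A_0$ and $A^*$, it contains, for each bucket with $\tau\le4W$, the dual at the $\tau$-checkpoint where that bucket had the largest value of $Q$.

\begin{lemma}\label{lem:time}
With high probability a stage takes $\Ot(m+D\sqrt{mn})$ time.
\end{lemma}

\begin{proof}
The initialization takes $\Ot(m)$ time. Each iteration has $\Ot(n)$ eligible edges, so by Fact~\ref{fact:gt} it takes $\Ot(n)$ time once they are known. The iterations, the evaluations for the offsets $U$, and the uses of Lemma~\ref{lem:add} take $\Ot(RnD)$ time in all.

By Lemma~\ref{lem:noise}(2,3), a class has $\Ot(n+m\mu/\tau_0)=\Ot(n+m/R)$ watched edges at any time. They are scanned $O(1+D/R)$ times per run, at a total cost of $\Ot(RnD+m+mD/R)$.

By Lemmas~\ref{lem:query} and \ref{lem:charge}, the inequality $b\le2W$, and (\ref{eq:overhead}), the queries of step 2 take $\Ot(Rn+m+D\sqrt{mn})$ time in all. By Fact~\ref{fact:exp} and Lemma~\ref{lem:noise}(3), the same bound covers the refiling.

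Finally, a bucket with $\tau\le4W$ has $O(\Lambda W/\tau)$ checkpoints per run. Let $A\in\mathcal A$ be the dual with the largest $Q$ among them. By Lemma~\ref{lem:query}(3,4), their queries take
\[
\Ot\Bigl(\frac W\tau\Bigl(n+\sum_ec_A(e)+\sqrt{\theta\nu n}\Bigr)\Bigr)
\]
time. The charges $c_A(e)$ are among those counted in Lemma~\ref{lem:charge}. By (\ref{eq:overhead}), the sum over all runs and buckets is $\Ot(nD+mD/R+D\sqrt{mn})$. Since $R=\Theta(\sqrt{m/n})$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1)$, a $(1-\epsilon)$-\MWM{} of a general graph with arbitrary weights can be computed in $\Ot(m+\epsilon^{-1}\sqrt{mn})$ time, with high probability.
\end{theorem}

\begin{proof}
Give both ends of each edge $e\in M_0$ the $y$-value $2w(e)$, and set all other dual values to zero. Every edge shares an end with an edge of $M_0$ that is at least as heavy. So this regular dual $A_0$ has $A_0(e)\ge2w(e)$ for all $e$, and $|A_0|=4w(M_0)$. Start with $\Gamma=w(M_0)$ and perform stages. If a stage returns a dual, it replaces $A_0$. If a stage returns a matching $M$, output $M$ if $2\Gamma\le\epsilon w(M_0)$, and otherwise halve $\Gamma$.

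By Lemma~\ref{lem:stage}, the conditions (\ref{eq:input}) and the inequalities $\OPT\le|A_0|\le\OPT+4\Gamma$ are maintained. A stage that returns a dual lowers $|A_0|$ by at least $\Gamma/2$. Hence there are at most nine stages for each value of $\Gamma$, and $O(\log(2/\epsilon))$ stages in all. The output satisfies
\[
w(M)\ge|A_0|-2\Gamma\ge(1-\epsilon)\OPT .
\]
The running time follows from Lemma~\ref{lem:time}, since $D=\Ot(\epsilon^{-1})$.
\end{proof}

The feasibility of the last dual $A_0$ can be checked in $\Ot(m)$ time, and it certifies the output. Restarting after a failed check or an overrun of the time bound gives an algorithm that is always correct and meets the same bound in expectation.

\begin{thebibliography}{99}

\bibitem{Ass24} S.~Assadi. A simple $(1-\epsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. In {\em Proc.\ SOSA}, 2024. arXiv:2307.02968.

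\bibitem{BBG22} A.~Bernstein, J.~van den Brand, M.~Probst Gutenberg, D.~Nanongkai, T.~Saranurak, A.~Sidford, and H.~Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. In {\em Proc.\ ICALP}, 2022.

\bibitem{BLN20} J.~van den Brand, Y.~T. Lee, D.~Nanongkai, R.~Peng, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang. Bipartite matching in nearly-linear time on moderately dense graphs. In {\em Proc.\ FOCS}, 2020.

\bibitem{CKL22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In {\em Proc.\ FOCS}, 2022.

\bibitem{Cla95} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. {\em J.\ ACM}, 42(2), 1995.

\bibitem{DP14} R.~Duan and S.~Pettie. Linear-time approximation for maximum weight matching. {\em J.\ ACM}, 61(1), 2014.

\bibitem{DPS11} R.~Duan, S.~Pettie, and H.-H. Su. Scaling algorithms for approximate and exact maximum weight matching. arXiv:1112.0790, 2011.

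\bibitem{DPS18} R.~Duan, S.~Pettie, and H.-H. Su. Scaling algorithms for weighted matching in general graphs. {\em ACM Trans.\ Algorithms}, 14(1), 2018.

\bibitem{Edm65} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. {\em J.\ Res.\ Nat.\ Bur.\ Standards}, 69B, 1965.

\bibitem{GT91} H.~N. Gabow and R.~E. Tarjan. Faster scaling algorithms for general graph-matching problems. {\em J.\ ACM}, 38(4), 1991.

\bibitem{HK12} C.-C. Huang and T.~Kavitha. Efficient algorithms for maximum weight matchings in general graphs with small edge weights. In {\em Proc.\ SODA}, 2012.

\bibitem{KV05} A.~Kalai and S.~Vempala. Efficient algorithms for online decision problems. {\em J.\ Comput.\ Syst.\ Sci.}, 71(3), 2005.

\bibitem{LLZ26} G.~Z. Li, J.~Li, and J.~Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591, 2026.

\bibitem{MV80} S.~Micali and V.~V. Vazirani. An $O(\sqrt{|V|}\cdot|E|)$ algorithm for finding maximum matching in general graphs. In {\em Proc.\ FOCS}, 1980.

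\bibitem{OAI26} OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, github.com/openai/math, 2026.

\bibitem{SW19} T.~Saranurak and D.~Wang. Expander decomposition and pruning: faster, stronger, and simpler. In {\em Proc.\ SODA}, 2019.

\bibitem{ZH} D.~W. Zheng and M.~Henzinger. Multiplicative auction algorithm for approximate maximum weight bipartite matching. {\em Math.\ Programming}, 2025. Preliminary version in {\em Proc.\ IPCO}, 2023.

\end{thebibliography}

\end{document}
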